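\documentclass[11pt]{amsart}
\usepackage{amssymb,cite,hyperref}
\usepackage[headings]{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\title[Asymptotic stability of the compact breather]{Asymptotic stability of the compact breather for a quasilinear Schr\"odinger equation with degenerate dispersion}
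\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the long-time dynamics of $iu_t=\bar u(uu_x)_x+\mu|u|^2u$ on $\R$. For all data of finite mass and energy we construct global dissipative solutions, with an arbitrarily small defect measure. In the focusing case we prove that the energy-minimizing compact breather is asymptotically stable in the energy space, among all dissipative solutions. The convergence is local in space and holds outside a set of times of density zero. We also show that every regular solution with the support of a breather breaks down in finite time unless it is a breather, and that all other compactons are unstable.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the long-time behavior of complex-valued solutions of
\begin{equation}\label{QLS}\tag{QLS}
iu_t=\bar u(uu_x)_x+\mu|u|^2u,\qquad x\in\R,
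\end{equation}
with $\mu\in\{-1,0,1\}$. The focusing equation, $\mu=1$, is a formal continuum version of the toy model for energy transfer in~\cite{CKSTT}; see~\cite{CMOS}. Its dispersion is proportional to $|u|^2$, and so disappears in vacuum. It is convenient to work with $q:=u^2$, which solves
\begin{equation}\label{q}
iq_t=|q|\,(q_{xx}+2\mu q).
\end{equation}
The mass and energy are
\[
M[q]=\int|q|\,dx,\qquad H[q]=\tfrac14\int|q_x|^2\,dx-\tfrac\mu2\int|q|^2\,dx,
\]
so the energy space is $X:=L^1\cap\dot H^1$.

For $\mu=1$ and $a>0$, equation \eqref{q} has the \emph{compact breather} solution $e^{-iat}\Phi_a$, where
\[
\Phi_a(x):=a\cos^2\bigl(\tfrac x{\sqrt2}\bigr)\one_I(x),\qquad I:=\bigl(-\tfrac\pi{\sqrt2},\tfrac\pi{\sqrt2}\bigr),\qquad M[\Phi_a]=\tfrac{\pi a}{\sqrt2}.
\]
Germain, Harrop-Griffiths and Marzuola~\cite{GHM} showed that $\Phi_a$ minimizes the energy at fixed mass. Thus the excess energy
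\[
\Delta[q]:=H[q]+\tfrac1{2\sqrt2\pi}M[q]^2
\]
is non-negative, and for $q\neq0$ it vanishes only at the functions $e^{i\gamma}\Phi_a(\cdot-h)$. Spectral stability was proved in~\cite{HRS}.

The available Cauchy theory is local in time. Call $u\in C([0,T]\times\R)$ a \emph{regular solution} on $(-x_0,x_0)$ if it vanishes for $|x|\geq x_0$ and is a smooth, nowhere zero solution of \eqref{QLS} for $|x|<x_0$, with $u_x$, $q_{xx}$ and $uq_{xxx}$ bounded. Such solutions conserve mass and energy. Harrop-Griffiths and Marzuola~\cite{HM} constructed them for a short time, for data that are analytic with respect to $|u_0|\partial_x$, and obtained orbital stability of the breather during that time. In Sobolev and H\"older spaces of high regularity the problem is ill-posed~\cite{JO}. Three questions were left open in~\cite{HM}: whether regular solutions break down, whether the stability of the breather survives on long timescales, and whether the traveling compactons of~\cite{GHM} are stable. We address all three.

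We use \emph{dissipative solutions}, defined in Section~\ref{s:reform}. They have a single-valued phase and satisfy \eqref{q}, the local conservation laws for mass and momentum, and the energy inequality. A non-negative measure $\nu$ is allowed to account for energy that has moved to infinite frequency. When $\nu=0$ they solve \eqref{q} in the sense of distributions.

\begin{thm}[Global existence]\label{t:exist}
Let $\mu\in\{-1,0,1\}$, $q_0\in X$ and $\epsilon>0$. There is a dissipative solution on $[0,\infty)$ with data $q_0$ such that $\nu(t)(\R)\leq\epsilon$ for almost every $t$.

If $u$ is a regular solution on $[0,T]$ with $|u(0,x)|\approx x_0-|x|$ for $|x|<x_0$, then every dissipative solution with data $u(0)^2$ satisfies $q=u^2$ and $\nu=0$ on $[0,T]$.
\end{thm}

Our main result describes all dissipative solutions that start near a breather.

\begin{thm}[Asymptotic stability of the breather]\label{t:main}
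Let $\mu=1$. There are constants $\delta_0,C>0$ with the following property. Let $q_0\in X$ have mass $\pi a_0/\sqrt2>0$, suppose that $\delta:=\Delta[q_0]/a_0^2\leq\delta_0$, and let $q$ be any dissipative solution with data $q_0$.
\begin{enumerate}
\item We have $\sup_{t\geq0}\inf_{\gamma,h\in\R}\|e^{-i\gamma}q(t,\cdot+h)-\Phi_{a_0}\|_X\leq a_0\,o(1)$ as $\delta\to0$.
\item There exist $a_+\in[(1-C\delta)a_0,a_0]$, real functions $h(t)$ and $\gamma(t)$ with $\gamma(t)/t\to-a_+$, and a set $\cN$ with $|\cN\cap[0,T]|=o(T)$, such that for every compact interval $I'\subset I$,
\[
\lim_{t\to\infty,\ t\notin\cN}\Bigl(\bigl\|e^{-i\gamma(t)}q(t,\cdot+h(t))-\Phi_{a_+}\bigr\|_{L^\infty(I)\cap H^1(I')}+\nu(t)\bigl(I'+h(t)\bigr)\Bigr)=0.
\]
\end{enumerate}
\end{thm}

No decay, symmetry, support condition or extra regularity is required of the perturbation. The next theorem shows why one has to go beyond regular solutions.

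\begin{thm}[Breakdown of regular solutions]\label{t:break}
Let $u$ be a regular solution on $(-x_0,x_0)$, defined for $0\leq t\leq T$, and let $q_0=u(0)^2$.
\begin{enumerate}
\item If $\mu\leq0$, then $T\leq2x_0^{3/2}H[q_0]^{-1/2}$.
\item If $\mu=1$ and $x_0\leq\pi/\sqrt2$, then either $u$ is a breather or $T\leq3\Delta[q_0]^{-1/2}$.
\item If $\mu=1$, $x_0\leq4$ and $q_0$ is as in Theorem~\ref{t:main}, then $u$ extends to a regular solution for all $t\geq0$ only if it is a breather.
\end{enumerate}
\end{thm}

The compactons of~\cite{GHM} are the solutions $e^{-iat}Q(x-st)$ of \eqref{q} with $\mu=1$ in which $Q=\rho e^{i\theta}$ is continuous, vanishes outside a bounded interval, and on that interval satisfies
\begin{equation}\label{compactons}
\rho>0,\qquad \rho_{xx}+2\rho=a,\qquad \tfrac12\rho_x^2+\rho^2-a\rho=B\geq0,\qquad \rho\theta_x=-s.
\end{equation}
The breather is the case $B=s=0$.

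\begin{thm}[Instability of the other compactons]\label{t:travel}
Let $(B,s)\neq(0,0)$ and $T>0$. There is $\epsilon>0$ such that every dissipative solution satisfies
\[
\sup_{0\leq t\leq T}\ \inf_{\gamma,h\in\R}\|e^{-i\gamma}q(t,\cdot+h)-Q\|_X\geq\epsilon .
\]
\end{thm}

\begin{rem}
We do not prove that $\nu$ can be taken to vanish identically, nor that dissipative solutions are unique after breakdown. Theorems~\ref{t:main} and~\ref{t:travel} hold for every dissipative solution, with or without defect. We also do not know whether the set $\cN$ can be removed. Convergence in Theorem~\ref{t:main} can only be local, since a small second breather may sit beside the first one forever.
\end{rem}

\begin{rem}
The compactons in Theorem~\ref{t:travel} are not themselves dissipative solutions. They violate the momentum law at their endpoints, where an external pressure $B+\frac12s^2$ is needed to hold them together. The theorem says that solutions obeying this law, including regular solutions, cannot follow them even briefly.
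\end{rem}

\subsection*{Outline of the proof}
Asymptotic stability in the energy space is known for certain semilinear Schr\"odinger equations on the line, by virial estimates for the linearized operator; see~\cite{M1,M2} and the survey~\cite{G}. Here the radiation runs into the endpoints of the breather, where it becomes as large as the breather itself. Linearization therefore fails, however small the perturbation is.

Instead we regard $\rho=|q|$ as the density of a fluid and label each particle by the mass to its left. The phase of a particle rotates at the rate $\rho_{xx}+2\rho$. Particles in the bulk rotate at a rate close to $a_0$, while particles that have come loose rotate more slowly on average and fall behind. We prove an almost monotonicity formula for the mass whose phase lag exceeds $t^{2/3}$. It selects a fixed interval $J$ of labels that stay locked to the bulk.

Time averages on $J$ then obey two identities: the mean stress is zero, and the mean rotation rate is the same for all particles. Near the endpoints of $J$, where fluctuations may be large, Jensen's inequality turns these into differential inequalities for two moments of the density. In the bulk they give a quadratic form in the fluctuations, which an explicit weight shows to be positive. Hence there are no fluctuations.

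Combining almost monotonicity with a rigidity theorem is the strategy of Martel and Merle~\cite{MM} for generalized KdV equations; here the monotonicity is in the phase instead of in space. Defect measures, restarting to reduce the defect, and weak--strong uniqueness by relative energy come from fluid mechanics~\cite{BDS,BFH,BGL}. Orbital stability follows the principle of~\cite{CL}, as in~\cite{HM}. Virial arguments for loss of regularity in degenerate KdV equations appear in~\cite{ZR,GHM2}.

Section~\ref{s:reform} introduces dissipative solutions and the mass coordinate, and Section~\ref{s:laws} derives two balance laws. Theorem~\ref{t:exist} is proved in Section~\ref{s:exist}, using Appendix~\ref{a:reg}. Section~\ref{s:rigid} contains the rigidity theorem, from which Theorem~\ref{t:main} is deduced in Section~\ref{s:main}. The remaining theorems are proved in Section~\ref{s:break}.

\section{Reformulation of the problem}\label{s:reform}

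\subsection{Dissipative solutions}
Write $q=\rho e^{i\theta}$ and $v=-\rho\theta_x$, so that $|q_x|^2=\rho_x^2+v^2$. Smooth nowhere zero solutions of \eqref{q} satisfy $\rho_t+(\rho v)_x=0$ and $v_t+\Pi_x=0$, where
\begin{equation}\label{Pi}
\Pi:=\tfrac32(\rho_x^2+v^2)-\tfrac12(\rho^2)_{xx}-\mu\rho^2=\tfrac32v^2+\tfrac12\rho_x^2-\rho\rho_{xx}-\mu\rho^2;
\end{equation}
see Appendix~\ref{a:reg}. We set
\[
E(t):=\tfrac14\int(\rho_x^2+v^2)\,dx-\tfrac\mu2\int\rho^2\,dx.
\]
Products such as $\rho q_{xx}=(\rho q_x)_x-\rho_xq_x$ are products of $H^1$ with $H^{-1}$. We write $\sgn q=q/|q|$ and $\sgn0=0$.

\begin{df}\label{d:sol}
A \emph{dissipative solution} with data $q_0\in X$ is a function $q\in C([0,\infty);L^1)\cap L^\infty((0,\infty);\dot H^1)$ with $q(0)=q_0$, together with a weakly continuous real-valued $v\colon[0,\infty)\to L^2$ and a measurable family of non-negative measures $\nu(t)$ on $\R$, such that the following hold with $\rho=|q|$.
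\begin{enumerate}
\item On $\cO:=\{(t,x):q(t,x)\neq0\}$ we have $q=\rho e^{i\theta}$ with $\theta$ real and continuous, and $v=-\rho\theta_x$. Also $v(0)=0$ where $q_0=0$.
\item In the sense of distributions on $(0,\infty)\times\R$,
\begin{gather}
iq_t=\rho(q_{xx}+2\mu q)-\tfrac12(\sgn q)\,\nu,\label{D-q}\\
\rho_t+(\rho v)_x=0,\qquad v_t+(\Pi+\tfrac32\nu)_x=0.\label{D-laws}
\end{gather}
\item For almost every $t$ we have $E(t)+\frac14\nu(t)(\R)\leq E(0)$.
\end{enumerate}
\end{df}

The function $u=\sqrt\rho\,e^{i\theta/2}$ is then a continuous square root of $q$. Regular solutions satisfy the definition on their lifespan with $\nu=0$, because all fluxes vanish at $\pm x_0$. Since $E$ is lower semicontinuous, $H[q(t)]\leq E(t)\leq E(0)=H[q_0]$ for every $t$. Since $\rho v$ is bounded in $L^1$, mass is conserved and
\begin{equation}\label{tight}
\int_{|x|\geq R}\rho(t)\,dx\leq\int_{|x|\geq R/2}\rho(0)\,dx+\frac{Ct}R.
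\end{equation}
On any interval of length at least one we also have
\begin{equation}\label{GN}
\|\rho\|_{L^\infty}\lesssim\|\rho\|_{L^1}+\|\rho\|_{L^1}^{1/3}\|\rho_x\|_{L^2}^{2/3}.
\end{equation}

We will use the following chain rule. Let $w$ be continuous and vector-valued, with $w\in L^2_tH^1_x$ and $w_t\in L^2_tH^{-1}_x$ locally. Then $\partial_tF(w)=F'(w)w_t$ for smooth $F$. This follows by mollifying in time, because $F'(w^\epsilon)\to F'(w)$ locally in $L^2_tH^1_x$. Finite measures belong to $H^{-1}$, so on $\cO$ equation \eqref{D-q} is equivalent to the mass equation together with
\begin{equation}\label{phase}
\rho(\theta_t+v\theta_x)=-\rho\rho_{xx}-2\mu\rho^2+\tfrac12\nu .
\end{equation}
Throughout, $\zeta$ is a smooth non-decreasing function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

\subsection{The mass coordinate}
Here and in Section~\ref{s:laws} we take $\mu=1$. Let $M>0$ be the mass, and define
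\[
m(t,x):=\int_{-\infty}^x\rho(t,y)\,dy,\qquad g(t,m(t,x)):=\rho(t,x)^{3/2}.
\]
Then $m_t+vm_x=0$. The map $m(t,\cdot)$ is injective on $\{\rho>0\}$ and pushes $\rho\,dx$ forward to Lebesgue measure on $(0,M)$. We may therefore regard $\rho$, $v$ and $\theta$ as functions of $m$, defined almost everywhere; for such functions a prime denotes $\partial_m$. By substitution, $g$ is the primitive of $\frac32\rho^{-1/2}\rho_x\in L^2(dm)$. Hence $g\in H^1_0(0,M)$, and the push-forward of $\rho_x^2\,dx$ is $\frac49g'^2\,dm$.

Define two measures on $[0,M]$ by
\begin{equation}\label{measures}
\kappa:=\tfrac49g'^2+\tfrac12m_\#(\one_{\rho>0}\,\nu),\qquad
\tau:=\tfrac{10}9g^{2/3}g'^2+m_\#\bigl(\tfrac12\rho v^2+\tfrac32\rho\nu\bigr).
\end{equation}
They satisfy
\begin{equation}\label{cone}
\kappa\geq\tfrac49g'^2,\qquad\tau\geq\tfrac52g^{2/3}\kappa .
\end{equation}
The \emph{rotation rate} and the \emph{stress} are the distributions
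\begin{equation}\label{OT}
\Omega(g,\kappa):=\tfrac13(g^2)''-\kappa+2g^{2/3},\qquad
\cT(g,\tau):=\tau-\tfrac14(g^{8/3})''-g^{4/3}.
\end{equation}

\begin{ex}[The breather in the mass coordinate]\label{e:breather}
For an interval $J$ of length $\pi a/\sqrt2$, let $g_J$ be the function $g$ associated with $\Phi_a$, translated to $J$. Then
\[
g_J''=-\tfrac32g_J^{-1/3},\qquad\tfrac29g_J'^2+g_J^{2/3}=a,
\]
and $\Omega=a$, $\cT=0$ on $J$. For $a=1$ and $J=(0,\pi/\sqrt2)$ we write $g_*=g_J$, $R_*=g_*^{2/3}$ and $\tau_*=\frac{10}9R_*g_*'^2$. In terms of $\varphi=|x|/\sqrt2$,
\[
R_*=\cos^2\varphi,\qquad|g_*'|=\tfrac3{\sqrt2}\sin\varphi,\qquad|dm|=\sqrt2\cos^2\varphi\,|d\varphi|.
\]
\end{ex}

\begin{lem}\label{l:coercive}
If $M=\pi/\sqrt2$, then for almost every $t$,
\[
\tfrac19\|g'-g_*'\|_{L^2(dm)}^2+\tfrac14\|v\|_{L^2(dx)}^2+\tfrac14\nu(\R)\leq\Delta[q_0].
\]
Without the term $\nu$, this holds for every $t$.
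\end{lem}
\begin{proof}
We have $E=\int(\frac19g'^2-\frac12g^{2/3})\,dm+\frac14\int v^2\,dx$ and $E(0)=H[\Phi_1]+\Delta[q_0]$. Expand about $g_*$, and use the equation for $g_*$ and concavity to get
\[
\tfrac29\int g_*'(g-g_*)'\,dm=\tfrac13\int g_*^{-1/3}(g-g_*)\,dm\geq\tfrac12\int(g^{2/3}-g_*^{2/3})\,dm.\qedhere
\]
\end{proof}

\begin{lem}\label{l:back}
Let $q_n$ be bounded in $X$ with mass $M$, and let $J\subset(0,M)$ be an open interval of length $\pi a/\sqrt2$. Suppose that $g_n\to g_J$ in $H^1_{\rm loc}(J)$ and $v_n\to0$ in $L^2_{\rm loc}(J)$. Let $h_n$ be the point whose label is the midpoint of $J$, and $\gamma_n$ the phase there. Then $e^{-i\gamma_n}q_n(\cdot+h_n)\to\Phi_a$ uniformly on $I$ and in $H^1_{\rm loc}(I)$.
\end{lem}
\begin{proof}
The maps $m\mapsto x-h_n$ have derivative $g_n^{-2/3}$, so they converge in $C^1_{\rm loc}(J)$ to a diffeomorphism onto $I$. Composing with their inverses gives $\rho_n(\cdot+h_n)\to\Phi_a$ in $H^1_{\rm loc}(I)$. The derivative $-v_n/\rho_n$ of the phase tends to zero locally in $L^2$. Uniform convergence up to the endpoints follows from equicontinuity.
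\end{proof}

\section{Two balance laws}\label{s:laws}

\begin{lem}[The mean stress vanishes]\label{l:stress}
For every dissipative solution and every $z\in C_c^\infty(0,M)$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\langle\cT(g,\tau),z\rangle\,dt=0.
\]
\end{lem}
\begin{proof}
Let $Z'=z$, let $\psi\in C_c^\infty(\R)$ equal $1$ on $[-1,1]$, and put $\Psi=Z(m)\psi(x/R)$ with $R=T^{3/2}$. The functions $\Psi,\Psi_x$ are continuous and $\Psi_t,\Psi_{xx}\in L^\infty_tL^2_x$. After mollification we may thus test the momentum law with $\Psi$:
\[
\frac d{dt}\int\Psi v\,dx=\int\Bigl(\Psi_tv+\Psi_x\bigl(\tfrac32\rho_x^2+\tfrac32v^2-\rho^2\bigr)+\Psi_{xx}\rho\rho_x\Bigr)dx+\tfrac32\int\Psi_x\,d\nu.
\]
Terms in which a derivative falls on $\psi$ are $O(1/R)$. The others add up to
\[
\int\psi\Bigl(z\rho\bigl(\tfrac52\rho_x^2+\tfrac12v^2-\rho^2\bigr)+z'\rho^3\rho_x\Bigr)dx+\tfrac32\int\psi z\rho\,d\nu=\langle\cT,z\rangle+O\Bigl(\sup_{|x|\geq R}\rho\Bigr).
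\]
By \eqref{tight} and \eqref{GN}, the error tends to zero as $T\to\infty$, uniformly for $t\leq T$. Finally $|\int\Psi v\,dx|\lesssim R^{1/2}=o(T)$.
\end{proof}

The next identity holds across vacuum, although $\theta$ may be unbounded near it.

\begin{lem}[Transport of the phase]\label{l:phase}
Let $F(t,m,\theta)=\widetilde F(t,m,\theta-\gamma(t))$, where $\gamma$ is Lipschitz and $\widetilde F$ is smooth and, on compact time intervals, bounded with all its derivatives. Then $\int F\,dm$ is locally Lipschitz in $t$, and
\begin{equation}\label{kinetic}
\frac d{dt}\int F\,dm=\int\bigl(F_t-2\rho F_\theta+\tfrac23F_{\theta m}\,gg'\bigr)dm+\int F_\theta\,d\kappa-\int_{\rho>0}F_{\theta\theta}\,\rho_xv\,dx.
\end{equation}
\end{lem}
\begin{proof}
Let $b(\rho)=\rho\zeta(\rho/\epsilon)$. On compact time intervals it is supported in a compact subset of $\cO$. The chain rule, the mass equation and \eqref{phase} give
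\[
(bF)_t+(bvF)_x=bF_t+\zeta(\rho/\epsilon)F_\theta\bigl(-\rho\rho_{xx}-2\rho^2+\tfrac12\nu\bigr)-(\rho b_\rho-b)Fv_x .
\]
Integrate in $x$, and integrate by parts in the terms containing $\rho_{xx}$ and $v_x$. Since $\rho\theta_x=-v$, all terms involving a derivative of $\zeta$ are bounded by
\[
C\int_{\epsilon\leq\rho\leq2\epsilon}(\rho_x^2+v^2+\rho^2)\,dx.
\]
This is bounded and tends to zero for each $t$ as $\epsilon\to0$. The remaining terms converge to those of \eqref{kinetic} by dominated convergence.
\end{proof}

\section{Proof of Theorem~\ref{t:exist}}\label{s:exist}

\subsection{Existence}
We approximate by the following system on $(-L,L)$, with Neumann conditions for $\rho$ and $\theta$:
\begin{equation}\label{reg}
\rho_t=(\rho^2\theta_x)_x,\qquad
\theta_t=-\rho_{xx}+\rho\theta_x^2-2\mu\rho-\epsilon\rho^{-1}(\log\rho)_{xx}+\epsilon\rho_t .
\end{equation}
Its energy is $E_\epsilon=E+\frac\epsilon4\int(\log\rho)_x^2\,dx$. The logarithmic term keeps $\rho$ positive, and the last term is a viscosity. The next lemma is proved in Appendix~\ref{a:reg}.

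\begin{lem}\label{l:reg}
Let $L\geq1$ and $\epsilon>0$. For $H^1$ data with $\min\rho>0$, system \eqref{reg} has a global solution with $\rho>0$ and $\rho,\theta\in L^2_tH^2_x\cap H^1_tL^2_x$ on bounded time intervals. It conserves mass and satisfies
\begin{gather}
E_\epsilon(t)+\tfrac\epsilon2\int_0^t\!\!\int\rho_t^2\leq E_\epsilon(0),\label{reg-E}\\
v_t+\Bigl(\Pi+\tfrac\epsilon2(\log\rho)_x^2-\epsilon(\log\rho)_{xx}+\epsilon\rho\rho_t\Bigr)_x=\epsilon\rho_x\rho_t.\label{reg-v}
\end{gather}
\end{lem}

To allow restarting later, we take slightly more general data. These consist of $q_0=\rho_0e^{i\theta_0}\in X$ with a prescribed continuous phase on $\{\rho_0>0\}$, and any $v_0\in L^2$ equal to $-\rho_0\theta_{0,x}$ on that set.

Let $K_n=\{\rho_0\geq\frac1n\}$. Choose $w_n,\chi_n\in C_c^\infty(\R\setminus K_n)$ with $\|w_n-v_0\|_{L^2(\R\setminus K_n)}\leq\frac1n$, $\chi_n\geq0$ and $\chi_n=1$ on $\supp w_n$. Put
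\[
\rho^n_0=(\rho_0-\tfrac1n)_++c_n\chi_n+c_n'.
\]
Let $\theta_0^n\in H^1(\R)$ equal $\theta_0$ on $K_n$ and have derivative $-w_n/c_n$ on $\supp\chi_n$. Choose, in this order, $c_n>0$ small, $L_n$ large, $c_n'>0$ small and $\epsilon_n>0$ small. Then on $(-L_n,L_n)$ we have $\|\rho_0^n-\rho_0\|_{X}+\|v_0^n-v_0\|_{L^2}\to0$ and $E_{\epsilon_n}(0)\to E(0)$. Let $q^n=\rho^ne^{i\theta^n}$ be the corresponding solutions. We pass to subsequences without comment.

By \eqref{reg-E} and \eqref{GN}, the functions $\rho^n$, $\rho^n_x$, $v^n$ and $\sqrt{\epsilon_n}(\log\rho^n)_x$ are bounded in $L^\infty_tL^2_x$, and $\sqrt{\epsilon_n}\rho^n_t$ is bounded in $L^2_{t,x}$. Hence $\rho^n_t$ and $\rho^n\theta^n_t$ are locally bounded in $L^2_tH^{-1}_x$. For fixed $r>0$, it follows that $\zeta(\rho^n/r)q^n$ is bounded in $L^\infty_tH^1_x$, with time derivative locally bounded in $L^2_tH^{-1}_x$. These functions are therefore locally equicontinuous, and they differ from $q^n$ by at most $2r$. Thus $q^n\to q$ locally uniformly. The bound \eqref{tight} holds uniformly in $n$, so the convergence also holds in $C([0,T];L^1)$. By \eqref{reg-v}, $v^n(t)\rightharpoonup v(t)$ in $L^2$, locally uniformly in $t$.

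On $\cO$ we have $e^{i\theta^n}\to\sgn q$ locally uniformly. So on each component of $\cO$, after subtracting multiples of $2\pi$, the functions $\theta^n$ converge locally uniformly to a continuous phase $\theta$, and $v=-\rho\theta_x$. No subtraction is needed on components meeting $t=0$, so $\theta(0)=\theta_0$.

Define $\nu\geq0$ by the weak-$*$ limit
\[
(\rho^n_x)^2+(v^n)^2+\tfrac{\epsilon_n}3(\log\rho^n)_x^2\ \rightharpoonup\ \rho_x^2+v^2+\nu.
\]
The energy inequality and \eqref{D-laws} follow, since the other terms containing $\epsilon_n$ in \eqref{reg-v} tend to zero in distributions.

On $\cO$ we have $\nu=\nu_1+\nu_2$, where $\nu_1$ and $\nu_2$ are the defects of $(\rho_x^n)^2$ and $(v^n)^2$. Passing to the limit in the equation for $\theta^n$ gives \eqref{phase} with $\nu_2$ in place of $\frac12\nu$. On the other hand, solutions of \eqref{reg} satisfy
\[
(\rho\theta)_t+(\rho v\theta)_x=\rho_x^2-\tfrac12(\rho^2)_{xx}-2\mu\rho^2-\epsilon(\log\rho)_{xx}+\epsilon\rho\rho_t.
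\]
Passing to the limit here and using the chain rule gives \eqref{phase} with $\nu_1$ in place of $\frac12\nu$. So $\nu_1=\nu_2=\frac12\nu$, and \eqref{D-q} holds on $\cO$. Consequently, on the whole half-plane,
\[
i\bigl(\zeta(\rho/r)q\bigr)_t=\zeta(\rho/r)\Bigl(\rho(q_{xx}+2\mu q)-\tfrac12(\sgn q)\nu\Bigr)-\tfrac ir\zeta'(\rho/r)\,q\,(\rho v)_x.
\]
Test this identity and integrate by parts once. The terms containing derivatives of $\zeta$ are bounded by the integral of $C(|q_x|^2+\rho^2)$ over $\{r\leq\rho\leq2r\}$ in a bounded time interval. Letting $r\to0$ proves \eqref{D-q}.

\subsection{Making the defect small}
Let $\epsilon$ now be as in the theorem. Let $t_1$ be the first time at which $E(t)\leq E(0)-\epsilon/4$, with $t_1=\infty$ if there is none. By lower semicontinuity $t_1$ is well defined and positive. The energy inequality gives $\nu(\R)\leq\epsilon$ for almost every $t<t_1$. If $t_1<\infty$, restart the construction from $(q,\theta,v)(t_1)$. The concatenation is again a dissipative solution. Each restart lowers $E$ by at least $\epsilon/4$, and $E$ is bounded below at fixed mass, so only finitely many restarts occur.

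\subsection{Weak--strong uniqueness}
Let $Q=u^2$, $d=x_0-|x|$ and $\cL=\partial_x^2+2\mu$. Since $|\partial_t\log|Q||\leq|\cL Q|\lesssim1$, we have $|Q|\approx d^2$. Hence $|\partial_x^jQ|\lesssim d^{2-j}$ for $j\leq3$ and $d>0$. For small $r$ put $\widetilde Q=\zeta(d/r)Q$ and $\Gamma=\cL\widetilde Q$. These functions are smooth and supported in $\{d\geq r\}$, and
\[
i\widetilde Q_t=|\widetilde Q|\Gamma+f,\qquad\|f\|_{H^1}^2+\|f\|_{L^1}\lesssim r^3,\qquad|\Gamma|+d\,|\Gamma_x|\lesssim1.
\]
Let $q$ be a dissipative solution with data $Q(0)$, and set
\[
w=q-\widetilde Q,\qquad M_r=\int\zeta(1-d/r)\rho\,dx,\qquad Y=\|w\|_{H^1}^2+\nu(\R)+M_r+r^3.
\]
As $H$ is quadratic and $|H[\widetilde Q]-H[Q]|\lesssim r^3$, the energy inequality gives
\begin{equation}\label{rel}
Y\lesssim\Bigl|\Re\int\bar\Gamma w\,dx\Bigr|+\|w\|_{L^2}^2+M_r+r^3 .
\end{equation}
The right side is $O(r^3)$ at $t=0$. We claim that each of its terms has derivative $O(r^{-3/2}Y^{3/2})$. Note that $Y\leq r^{-3/2}Y^{3/2}$, and that
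\[
iw_t=\rho\cL w+(\rho-|\widetilde Q|)\Gamma-f-\tfrac12(\sgn q)\nu.
\]
Thus $\|w_t\|_{H^{-1}}\lesssim Y^{1/2}$, which handles $\|w\|_{L^2}^2$.

Let $p$ be the maximum of $\rho$ on $\{-2r\leq d\leq0\}$. There $q=w$, so
\[
p\lesssim r^{1/2}\|w_x\|_{L^2}+r^{-1}M_r\lesssim r^{-1}Y.
\]
The mass equation gives $|\dot M_r|\lesssim r^{-1/2}p\|w_x\|_{L^2}$, which handles $M_r$.

Finally,
\[
\frac d{dt}\Re\int\bar\Gamma w\,dx=\Im\int\bigl((\rho-|\widetilde Q|)\bar\Gamma-\bar f\,\bigr)\cL w\,dx+O(Y).
\]
The quantity $|(\rho-|\widetilde Q|)_x|$ is at most $|w_x|+C|w|/d$ where $d\geq2r$, and at most $|w_x|+Cr$ where $r\leq d\leq2r$. By Hardy's inequality applied to $w-w(\pm x_0)$,
\[
\|(\rho-|\widetilde Q|)\Gamma\|_{H^1}\lesssim\|w\|_{H^1}+\|w/d\|_{L^2(d\geq r)}+r^{3/2}\lesssim Y^{1/2}+r^{-1/2}p\lesssim r^{-3/2}Y.
\]
This proves the claim.

By \eqref{rel}, the function $y=Y/r^3$ satisfies $y(t)\leq C+C\int_0^ty^{3/2}$ almost everywhere, with $C$ independent of $r$. So $Y\lesssim r^3$ on an interval $[0,t_0]$ independent of $r$. Letting $r\to0$ gives $q=Q$ and $\nu=0$ there. Since $H[Q]$ is conserved, the argument can be repeated in steps of length $t_0$ up to time $T$.\qed

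\section{Rigidity of time averages}\label{s:rigid}

Limits of time averages are probability measures on triples $(g,\kappa,\tau)$. We write $\E$ for the expectation.

\begin{prop}\label{p:rigid}
There is $\eta>0$ with the following property. Let $M=\pi/\sqrt2$, let $J=(m_-,m_+)\subset(0,M)$ contain $M/2$, and let $|a-1|\leq\eta$. Let $(g,\kappa,\tau)$ be a random triple, where $0\leq g\in H^1_0(0,M)$ and $\kappa,\tau$ are non-negative measures of uniformly bounded mass. Suppose that almost surely \eqref{cone} holds on $J$ and
\[
g(m_\pm)=0,\qquad\|g'-g_*'\|_{L^2}+\|\tau-\tau_*\|_{TV}\leq\eta.
\]
Suppose also that
\begin{equation}\label{averages}
\E\,\cT(g,\tau)=0\quad\text{and}\quad\E\,\Omega(g,\kappa)=a\qquad\text{on }J.
\end{equation}
Then $|J|=\pi a/\sqrt2$, and almost surely $g=g_J$ and $\tau=\frac{10}9g_J^{2/3}g_J'^2$ on $J$.
\end{prop}

\begin{proof}
Let $K=[b,M-b]$, where $b$ is a small absolute constant fixed in Step~5. We write $o(1)$ for quantities tending to zero with $\eta$. Since $g=g_*+o(1)$ uniformly, we have $K\subset J$ for small $\eta$. When a function of bounded variation multiplies a measure, we use the mean of its one-sided limits. With this convention $(f^2)'=2ff'$.

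\smallskip
\emph{Step 1: A lower bound at the endpoints.} Let $N=\E g^2$. The second identity in \eqref{averages} reads
\begin{equation}\label{N}
\tfrac13N''=a+\E\kappa-2\E g^{2/3}.
\end{equation}
So $N$ is strictly convex on each of the two subintervals of $J$ where $R_*\leq\frac14$. As $N\geq0$ and $N(m_\pm)=0$, it is positive there, and hence on all of $J$.

By \eqref{cone} and Cauchy--Schwarz, $\E\kappa\geq\frac49\E g'^2\geq N'^2/(9N)$. Let $0<a_1<a$. Near $m_-$ we obtain $N''\geq3a_1+N'^2/(3N)$. In other words, $Y=N^{2/3}$ satisfies $Y''\geq2a_1Y^{-1/2}$. Thus $Y$ is convex and increasing near $m_-$. Multiplying by $2Y'$ and integrating gives $Y'^2\geq8a_1Y^{1/2}$, that is, $(N^{1/2})'\geq3\sqrt{a_1/2}$.

Define
\[
G:=(\E g^{8/3})^{3/8},\qquad R:=G^{2/3}.
\]
Jensen's inequality gives $G\geq N^{1/2}$. Therefore $G>0$ on $J$, and
\begin{equation}\label{slope}
\liminf_{m\downarrow m_-}\frac{G(m)}{m-m_-}\geq3\sqrt{a/2}.
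\end{equation}

\smallskip
\emph{Step 2: The stress identity.} Let $k=(g/G)^{4/3}$. Then $\E k^2=1$, so $\E kk'=0$ and $1-\E k=\frac12\E(k-1)^2$. We measure fluctuations by $D=D_0+D_1$, where
\[
D_0:=\tfrac12R^2\E(k-1)^2,\qquad D_1:=\tfrac58R^4\E k'^2+\bar\tau,\qquad\bar\tau:=\E\bigl(\tau-\tfrac{10}9g^{2/3}g'^2\bigr)\geq0.
\]
Since $g^{4/3}=R^2k$ and $\frac{10}9g^{2/3}g'^2=\frac58((g^{4/3})')^2$, we have
\[
\E\tau=\tfrac58((R^2)')^2+D_1,\qquad\E g^{4/3}=R^2-D_0.
\]
The first identity in \eqref{averages} is $\frac14(R^4)''=\E\tau-\E g^{4/3}$. It shows that $G'$ has locally bounded variation on $J$, and that
\begin{equation}\label{G}
G''=-\tfrac32G^{-1/3}+\tfrac32G^{-5/3}D.
\end{equation}
Consequently the local amplitude $A:=\frac29G'^2+R$ satisfies
\begin{equation}\label{A}
A'=\tfrac23G'G^{-5/3}D.
\end{equation}
The function $G^{8/3}-g_*^{8/3}$ is uniformly $o(1)$ on $J$, and its second derivative has total variation $o(1)$. So its first derivative is uniformly $o(1)$. Hence, uniformly on $K$ and almost surely,
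\begin{equation}\label{close}
G=g_*+o(1),\qquad G'=g_*'+o(1),\qquad A=1+o(1),\qquad k=1+o(1).
\end{equation}

\smallskip
\emph{Step 3: Crossing the endpoint layers.} By \eqref{slope}, $G^{-1/3}$ is integrable near $m_-$. By \eqref{G}, the limit $G'(m_-+)$ then exists, and by \eqref{slope} it is at least $3\sqrt{a/2}$. So $A(m_-+)\geq a$.

Move to the right from $m_-$. As long as $G'>0$, the function $A$ is non-decreasing by \eqref{A}, and so $\frac29G'^2\geq a-R$. On $(m_-,2b)$ we have $a-R\geq\frac12$, and $G'$ has no downward jumps by \eqref{G}. Thus $G'$ stays bounded away from zero, and
\begin{equation}\label{layer}
G'>0,\qquad A\geq a,\qquad A\text{ is non-decreasing}\qquad\text{on }(m_-,2b).
\end{equation}
The mirror image of this statement holds on $(M-2b,m_+)$.

\smallskip
\emph{Step 4: The phase identity in the bulk.} Put
\[
\beta=1-\E k^{3/2},\qquad\tilde\beta=1-\E k^{1/2},\qquad\bar\kappa=\E(\kappa-\tfrac49g'^2).
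\]
From $g=Gk^{3/4}$ we get $N=G^2(1-\beta)$, $\E g^{2/3}=R(1-\tilde\beta)$ and
\[
\E g'^2=G'^2(1-\beta)-GG'\beta'+\tfrac9{16}G^2\E(k^{-1/2}k'^2).
\]
By \eqref{G}, we also have $\frac13(G^2)''-\frac49G'^2+2R=A+D/R$. Substituting into \eqref{N} and multiplying by $R$ gives the exact identity
\begin{equation}\label{exact}
\tfrac13(R^4\beta')'=R(A-a)+(1-\beta)D-RA\beta+2R^2(\beta-\tilde\beta)-\tfrac14R^4\E(k^{-1/2}k'^2)-R\bar\kappa .
\end{equation}

Because $\E k^2=1$, we may write $1-\E k^p=\E\psi_p(k)$, where $\psi_p(k)=1-k^p+\frac p2(k^2-1)$. For both $p=\frac12$ and $p=\frac32$, this function has a double zero at $k=1$ with second derivative $\frac34$. So on $K$, both $R^2\beta$ and $R^2\tilde\beta$ equal $(\frac34+o(1))D_0$. Moreover $|\beta'|\leq\E(|k-1||k'|)$, and therefore
\begin{equation}\label{beta}
\tfrac13R^4|\beta'|\leq\tfrac16R\bigl(R^2\E(k-1)^2+R^4\E k'^2\bigr)\leq RD.
\end{equation}
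By \eqref{cone}, $\bar\tau\geq\frac52\E[g^{2/3}(\kappa-\frac49g'^2)]$. Together with \eqref{close}, this gives
\[
\tfrac14R^4\E(k^{-1/2}k'^2)+R\bar\kappa\leq(\tfrac25+o(1))D_1\quad\text{on }K.
\]
Since $\frac25\leq\frac3{4R_*}$, we conclude from \eqref{exact} that
\begin{equation}\label{bulk}
\tfrac13(R^4\beta')'\geq R(A-a)+\Bigl(1-\frac3{4R_*}-o(1)\Bigr)D\qquad\text{on }K.
\end{equation}

\smallskip
\emph{Step 5: Positivity.} Let $z$ be smooth and supported in $K$, with $0\leq z\leq1$, $|z'|\leq2/b$, and $z=1$ on $[2b,M-2b]$. By Step~3, for almost every $m\in K$,
\[
A(m)-a\geq A'([b,m])\quad\text{if }m<\tfrac M2,\qquad A(m)-a\geq-A'([m,M-b])\quad\text{if }m>\tfrac M2.
\]
Fubini's theorem, \eqref{A} and \eqref{close} now give
\[
\int zR(A-a)\,dm\geq\int_K(W-o(1))\,dD,\qquad W(m):=\tfrac23g_*'(m)g_*(m)^{-5/3}\int_m^{M/2}zR_*.
\]
Test \eqref{bulk} with $z$, and use \eqref{beta} on the left side. We obtain
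\begin{equation}\label{final}
\int_K\Bigl(W+z\Bigl(1-\frac3{4R_*}\Bigr)-R_*|z'|-o(1)\Bigr)dD\leq0.
\end{equation}

On $[2b,M-2b]$, Example~\ref{e:breather} gives
\[
W=\frac{2\sin\varphi}{\cos^5\varphi}\int_0^\varphi\cos^4s\,ds\geq2\tan^2\varphi,\qquad1-\frac3{4R_*}=\tfrac14-\tfrac34\tan^2\varphi,
\]
where we used $\cos^4s\geq\cos^3\varphi\cos s$. On the rest of $K$ we have $g_*\approx b$ and $|g_*'|\approx1$. So there $W\gtrsim b^{-5/3}$, whereas $R_*^{-1}\lesssim b^{-2/3}$ and $R_*|z'|\lesssim b^{-1/3}$. Fix $b$ small, and then $\eta$ small. The integrand in \eqref{final} is then at least $\frac18$, so $D=0$ on $K$.

It follows that $k=1$ and $\bar\kappa=0$ on $K$, and \eqref{exact} gives $A=a$ in the interior of $K$. By \eqref{layer}, $A=a$ on $(m_-,2b)$ too, and then $D=0$ there by \eqref{A}. The same holds at the other end. Thus $D=0$ on $J$, which means that almost surely $g=G$ and $\tau=\frac{10}9G^{2/3}G'^2$ on $J$. Finally $G''=-\frac32G^{-1/3}$, $A=a$ and $G(m_\pm)=0$. Uniqueness for this ODE, starting at the maximum of $G$, gives $|J|=\pi a/\sqrt2$ and $G=g_J$.
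\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

Using the symmetry $q\mapsto cq(ct,x)$, we assume $a_0=1$.

\subsection{Orbital stability}
Consider solutions with $\delta_n\to0$, evaluated at arbitrary times. By Lemmas~\ref{l:coercive} and~\ref{l:back} with $J=(0,M)$, they converge to $\Phi_1$ uniformly on $I$ after translation and rotation. They have the same mass as $\Phi_1$, so they converge in $L^1(\R)$. Their energies converge to $H[\Phi_1]$, so the weak convergence in $\dot H^1$ is strong. This proves (1).

\subsection{Almost monotonicity of the phase lag}
Let $\eta\leq\frac18$ be as in Proposition~\ref{p:rigid}, and let $K_0=\{R_*\geq\frac1{10}\}$. We discard the null set of times at which the energy inequality fails. By Lemma~\ref{l:coercive}, for small $\delta_0$ we have
\begin{equation}\label{small}
\|g'-g_*'\|_{L^2}+\|\tau-\tau_*\|_{TV}\leq\eta,\qquad\rho\geq\tfrac1{20}\text{ on }K_0,\qquad\rho\leq\tfrac18\text{ outside }K_0.
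\end{equation}
We also have
\begin{equation}\label{theta}
\int g^2\theta'^2\,dm=\int_{\rho>0}v^2\,dx\lesssim1.
\end{equation}

Fix a smooth $z_0\geq0$ supported in $K_0$ with integral one, and let $\gamma(t)=\int z_0\theta\,dm$. On bounded time intervals $\theta$ is bounded for $m\in K_0$, so Lemma~\ref{l:phase} applies to $F=z_0(m)\theta$ after truncation. It gives
\[
\dot\gamma=-\alpha(t),\qquad\alpha(t):=\langle\Omega(g,\kappa),z_0\rangle.
\]
By Lemma~\ref{l:coercive}, $|\alpha-1|\leq\eta$ if $\delta_0$ is small. Define the \emph{lag} $\ell=\theta-\gamma(t)$. By \eqref{theta} it is uniformly bounded on $K_0$.

Let $\lambda=t^{2/3}$. Let $\sigma(s)=1-\zeta(|s|)$, and write $\sigma^t(m)=\sigma(\ell(t,m)/\lambda)$.

\begin{lem}\label{l:lag}
As $t\to\infty$, the function $\sigma^t$ converges weakly in $L^2(0,M)$.
\end{lem}
\begin{proof}
The function $\sigma$ is a difference of two smooth non-decreasing functions $\Theta$ with $\Theta'$ supported in $\{1\leq|s|\leq2\}$. It suffices to treat one such $\Theta$. For $z\in C^\infty([0,M])$, Lemma~\ref{l:phase} gives
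\[
\frac d{dt}\int z\,\Theta\Bigl(\frac\ell\lambda\Bigr)dm
=\frac1\lambda\int\Theta'\Bigl(\frac\ell\lambda\Bigr)\Bigl[z\Bigl(\alpha-2\rho-\dot\lambda\frac\ell\lambda\Bigr)dm+z\,d\kappa+\tfrac23z'gg'\,dm\Bigr]+O(t^{-4/3}).
\]
For large $t$, the factor $\Theta'(\ell/\lambda)$ vanishes on $K_0$. Where it does not vanish, we therefore have $\alpha-2\rho-\dot\lambda\ell/\lambda\geq\frac12$. Take $z=1$. Since $\int\Theta\,dm$ is bounded, we get
\[
\int_1^\infty\frac1\lambda\int\Theta'\Bigl(\frac\ell\lambda\Bigr)(dm+d\kappa)\,dt<\infty.
\]
As $|g'|\,dm\lesssim dm+d\kappa$, the derivative above is now integrable in time for every $z$.
\end{proof}

\subsection{The particles that remain in the breather}
Let $\mathcal G$ be the set of uniform limits of $g(t_n)$ along sequences $t_n\to\infty$. Let $J=(m_-,m_+)$ be the component containing $K_0$ of the open set $\bigcup_{g\in\mathcal G}\{g>0\}$. Then
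\begin{equation}\label{ends}
g(m_\pm)=0\quad\text{for every }g\in\mathcal G.
\end{equation}
By Lemma~\ref{l:coercive}, $m_-\lesssim g_*(m_-)\leq3\sqrt{m_-\delta}$, so $m_-\lesssim\delta$. Similarly $M-m_+\lesssim\delta$. Hence
\[
a_+:=\tfrac{\sqrt2}\pi|J|\in[1-C\delta,1].
\]

Suppose that $g(t_n)\to g\in\mathcal G$. On any compact interval where $g>0$, the oscillation of $\theta(t_n)$ stays bounded by \eqref{theta}, so that of $\sigma^{t_n}$ tends to zero. The limit in Lemma~\ref{l:lag} is therefore locally constant on $J$. It equals $1$ on $K_0$, and hence on $J$. Since $0\leq\sigma\leq1$, we conclude that
\begin{equation}\label{locked}
\sigma^t\to1\quad\text{strongly in }L^2(J)\text{ as }t\to\infty.
\end{equation}

\subsection{Convergence}
The triple $\xi(t)=(g,\sigma^t\kappa,\tau)$ lies in a compact metrizable set, where $g$ has the uniform topology and the measures have the weak-$*$ topology. Let $T_n\to\infty$. Along a subsequence, the laws of $\xi(t)$ for $t$ uniformly distributed in $[0,T_n]$ converge to a probability measure $\mathbb P$, and the averages of $\alpha$ converge to a number $a$ with $|a-1|\leq\eta$.

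We check the hypotheses of Proposition~\ref{p:rigid}. Each point in the support of $\mathbb P$ is a limit of $\xi(t_j)$ with $t_j\to\infty$. It inherits \eqref{ends}, the first bound in \eqref{small}, and the second inequality in \eqref{cone}. By \eqref{locked}, $\sigma^{t_j}g'(t_j)\rightharpoonup g'$ in $L^2(J)$. Since $\sigma^t\kappa\geq\frac49(\sigma^tg')^2$, the limit also satisfies the first inequality in \eqref{cone} on $J$. Lemma~\ref{l:stress} gives $\E\cT=0$.

For the rotation rate, let $z\in C_c^\infty(J)$ and $S(s)=\int_0^s\sigma$. Apply Lemma~\ref{l:phase} to $F=z\lambda S(\ell/\lambda)$, and then use \eqref{locked}. As $t\to\infty$,
\begin{align*}
\frac d{dt}\int F\,dm&=\int\sigma^t\bigl(z(\alpha-2\rho)+\tfrac23z'gg'\bigr)dm+\int z\sigma^t\,d\kappa+O(t^{-1/3})\\
&=\alpha(t)\int z\,dm-\langle\Omega(g,\sigma^t\kappa),z\rangle+o(1).
\end{align*}
Because $|F|\lesssim t^{2/3}$, the left side has mean zero in the limit. So $\E\Omega=a$ on $J$.

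Proposition~\ref{p:rigid} now shows that $a=a_+$, and that $\mathbb P$ is supported on the closed set
\[
\mathcal B=\bigl\{(g,\kappa,\tau):\ g=g_J\text{ and }\tau=\tfrac{10}9g_J^{2/3}g_J'^2\text{ on }J\bigr\}.
\]
Neither $a_+$ nor $\mathcal B$ depends on the sequence $T_n$. Hence $\gamma(t)/t\to-a_+$, and the time average of the distance from $\xi(t)$ to $\mathcal B$ tends to zero. By the Koopman--von Neumann lemma, this distance tends to zero outside a set $\cN$ of density zero.

As $t\to\infty$ outside $\cN$, we thus have on $J$
\[
g\to g_J\text{ uniformly},\qquad g'\rightharpoonup g_J',\qquad\tau\rightharpoonup\tfrac{10}9g_J^{2/3}g_J'^2.
\]
Compare with the definition \eqref{measures} of $\tau$. By lower semicontinuity, its first term already accounts for the whole limit. So $g\to g_J$ in $H^1_{\rm loc}(J)$, and $m_\#(v^2+\nu)\to0$ on compact subsets of $J$. Lemma~\ref{l:back} gives the asserted convergence of $q$. Its proof shows that the labels of $I'+h(t)$ stay in a compact subset of $J$, which gives the convergence of $\nu$. The phase used in that lemma differs from $\gamma(t)$ by a bounded amount, so it has the same mean frequency.\qed

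\section{Breakdown and instability}\label{s:break}

\begin{proof}[Proof of Theorem~\ref{t:break}]
Let $d=x_0-|x|$. For a regular solution, $\rho=O(d^2)$ and $|q_x|=O(d)$. Since $\rho\rho_{xx}=\Re(\bar qq_{xx})+v^2$, also $\Pi=O(d^2)$. These bounds remove all boundary terms below.

(1) The momentum law gives
\begin{equation}\label{virial}
\frac d{dt}\int xv\,dx=P[q]:=\int\bigl(\tfrac32|q_x|^2-\mu\rho^2\bigr)dx.
\end{equation}
For $\mu\leq0$ we have $P\geq2H$ and $|\int xv\,dx|\leq2x_0^{3/2}H^{1/2}$. The bound on $T$ follows.

(2) Write $\Phi=\Phi_1$ and $\rho=\Phi f$, and integrate over $(-x_0,x_0)\subset I$. Then $f$ is bounded and $\Phi f_x=O(d)$. Since $\Pi=0$ for the breather, \eqref{Pi} gives
\[
\frac\Pi\Phi=\frac{3v^2}{2\Phi}+\tfrac12\Phi f_x^2-f(\Phi f_x)_x.
\]
The derivative of $\sqrt2\tan(x/\sqrt2)$ is $1/\Phi$. So $V=\int\sqrt2\tan(x/\sqrt2)\,v\,dx$ satisfies
\begin{equation}\label{riccati}
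\dot V=\frac32\int\Bigl(\frac{v^2}\Phi+\Phi f_x^2\Bigr)dx.
\end{equation}
Cauchy--Schwarz gives $V^2\leq\sqrt2\pi\int v^2/\Phi\,dx$.

Next extend $f$ by zero to $I$, and choose $a$ so that $w=\rho-a\Phi$ has integral zero. Using $\Phi_{xx}+2\Phi=1$ on $I$, we find
\[
4\Delta=\int_I(v^2+w_x^2-2w^2)\,dx=\int_I\bigl(v^2+\Phi^2f_x^2-\Phi(f-a)^2\bigr)dx\leq\tfrac23\dot V.
\]
Thus $\dot V\geq\max\{6\Delta,cV^2\}$, where $c=3/(2\sqrt2\pi)$ and $\Delta$ is conserved. If $\Delta=0$, the solution is a breather. Otherwise
\[
T\leq\int_\R\frac{dV}{\max\{6\Delta,cV^2\}}=\frac4{\sqrt{6c\Delta}}\leq\frac3{\sqrt\Delta}.
\]

(3) Suppose that the solution is global. By \eqref{virial}, the bounded function $P[q(t)]$ has time average zero. So there are $t_n\to\infty$ outside $\cN$ with $\limsup P[q(t_n)]\leq0$. By Theorem~\ref{t:main}, a subsequence of $\rho(t_n)$ converges uniformly, and weakly in $H^1$, to $\Phi_{a_+}(\cdot-h)+r$. Here $r$ vanishes on $I+h$ and outside $[-4,4]$.

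Since $P[\Phi_{a_+}]=0$, lower semicontinuity gives $P[r]\leq\liminf P[q(t_n)]\leq0$. But $r$ is supported in two intervals of length at most $8-\sqrt2\pi<\pi\sqrt{3/2}$. Wirtinger's inequality forces $r=0$, and then $P[q(t_n)]\to0$. As $H=\frac16P-\frac13\int\rho^2$, the mass and energy of $q_0$ are those of $\Phi_{a_+}$. Hence $\Delta[q_0]=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:travel}]
Let $L$ be the length of $\supp Q$, and take $\psi\in C_c^\infty(\R)$ with $\psi(x)=x$ for $|x|\leq2L$. By \eqref{D-laws}, the translation-invariant functional $V=\int(\psi*\rho)v\,dx$ satisfies
\begin{equation}\label{interaction}
\dot V=\bigl\langle\Pi+\tfrac32\nu,\psi_x*\rho\bigr\rangle-\int\bigl(\psi_x*(\rho v)\bigr)v\,dx.
\end{equation}
By \eqref{compactons}, the profile $Q$ has $v=s$ and $\Pi=\frac32s^2+B$ on its support; we take both to vanish elsewhere. Evaluated at $Q$ with $\nu=0$, the right side of \eqref{interaction} equals
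\[
c:=M[Q]\,L\,(B+\tfrac12s^2)>0.
\]

Suppose that a sequence of dissipative solutions stays within $o(1)$ of the orbit of $Q$ on $[0,T]$. Then $H[q(t)]-H[q(0)]\to0$ uniformly. By the energy inequality, $\nu(\R)$ and $\int_{\rho=0}v^2\,dx$ tend to zero uniformly. Moreover, the map
\[
q\mapsto\overline{\sgn q}\;q_x=\rho_x-iv\one_{\rho>0}
\]
is continuous from $X$ to $L^2$, by dominated convergence. Thus $V(T)-V(0)\to0$, while $\dot V\to c$ in $L^\infty(0,T)$. This is a contradiction.
\end{proof}

\appendix
\section{The regularized system}\label{a:reg}

\begin{proof}[Proof of Lemma~\ref{l:reg}]
System \eqref{reg} has the form
\[
\rho_t=-2\frac{\delta E_\epsilon}{\delta\theta},\qquad\theta_t=2\frac{\delta E_\epsilon}{\delta\rho}+\epsilon\rho_t.
\]
Project the equations and data onto the first $n$ Neumann eigenfunctions. For large $n$ the initial density is positive. The resulting ODE conserves mass and satisfies \eqref{reg-E} with equality. By \eqref{GN}, the functions $\rho_x$, $\rho\theta_x$ and $(\log\rho)_x$ are bounded in $L^2$. As the mass is fixed, $\rho$ is bounded above and below. So $\theta_x$ is bounded in $L^2$, and the mean of $\theta$ grows at most linearly. The ODE solutions are therefore global. Constants here may depend on $\epsilon$, $L$ and the data, but not on $n$.

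We use $\|f_x\|_{L^\infty}^2\leq2\|f_x\|_{L^2}\|f_{xx}\|_{L^2}$ for $f=\rho,\theta$. Testing the first equation with $\theta_{xx}$ gives $\|\theta_{xx}\|_{L^2}\lesssim1+\|\rho_t\|_{L^2}$. Testing the second with $\rho_{xx}$ gives
\[
\int(1+\epsilon\rho^{-2})\rho_{xx}^2\leq\frac d{dt}\int\rho_x\theta_x+\int\theta_{xx}\rho_t+C\int\bigl(1+\rho_x^2+\theta_x^2+|\rho_t|\bigr)|\rho_{xx}|.
\]
Since $\|f_x^2\|_{L^2}\lesssim\|f_{xx}\|_{L^2}^{1/2}$, the bound \eqref{reg-E} controls $\rho$ and $\theta$ in $L^2_tH^2_x$ on bounded time intervals. The equations then control them in $H^1_tL^2_x$. By the Aubin--Lions lemma, a subsequence converges uniformly and in $L^2_tH^1_x$. The limit solves \eqref{reg} and satisfies \eqref{reg-E}.

For functions in $H^1_{t,x}$ we have $v_t+(\rho\theta_t)_x=\rho_x\theta_t-\rho_t\theta_x$. From \eqref{reg},
\begin{align*}
\rho\theta_t&=v^2-\rho\rho_{xx}-2\mu\rho^2-\epsilon(\log\rho)_{xx}+\epsilon\rho\rho_t,\\
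\rho_x\theta_t-\rho_t\theta_x&=-\Bigl(\tfrac12v^2+\tfrac12\rho_x^2+\mu\rho^2+\tfrac\epsilon2(\log\rho)_x^2\Bigr)_x+\epsilon\rho_x\rho_t.
\end{align*}
Combining these gives \eqref{reg-v}.
\end{proof}

\end{document}
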